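\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\newtheorem{dref}{Definition}[section]
\newtheorem{lemma}[dref]{Lemma}
\newtheorem{theo}[dref]{Theorem}
\newtheorem{prop}[dref]{Proposition}
\newtheorem{remark}[dref]{Remark}
\newtheorem{cor}[dref]{Corollary}
\newenvironment{proof}{\par\noindent{\bf Proof.}}{\hfill$\Box$\medskip}
\numberwithin{equation}{section}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cT}{{\cal T}}
\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}

\title{Local analytic regularity in the nonlinear Calder\'on problem along almost every ray}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the Dirichlet-to-Neumann (DN) map of a Schr\"odinger operator with smooth potential in dimension $n\ge3$, near a point where the boundary is analytic. For every ray of frequencies outside a pluripolar set, the potential is analytic up to the boundary if and only if the symbol of the DN map along that one ray is a classical analytic symbol. This is a nonlinear version of a theorem of Sj\"ostrand and Uhlmann. We also prove that every formal analytic symbol on a ray, with the correct two leading terms, comes from exactly one germ of analytic potential.

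\medskip\centerline{\bf R\'esum\'e}
Pour tout rayon de fr\'equences hors d'un ensemble pluripolaire, un potentiel lisse est analytique jusqu'au bord si et seulement si le symbole de son application DN est analytique le long de ce rayon. Tout symbole analytique formel sur un rayon, ayant les deux premiers termes voulus, provient d'un unique germe de potentiel analytique.
\end{abstract}

\tableofcontents

\section{Introduction}\label{int}

This paper concerns the {\sl nonlinear} Calder\'on problem with local data which are not overdetermined. We begin with the background.

Calder\'on's problem asks whether a conductivity, or a Schr\"odinger potential, is determined by its DN map. The formal symbol of that map determines the Taylor series of the coefficient at the boundary \cite{KV,SU2,LU}. For $n\ge3$, interior uniqueness from data on the whole boundary was proved in \cite{SU1}. The local problem, with data on an arbitrary open piece of the boundary, was long understood only after linearization: at the zero potential in \cite{DKSU}, and in analytic backgrounds in \cite{SjUh,BLU}. It has recently been solved for smooth metrics in \cite{OAI}. Bounded potentials were then treated in \cite{CFKU}, and a proof based on complex geometric optics was given in \cite{FK}.

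These uniqueness theorems use an operator on the boundary, that is a function of $2n-2$ variables, to determine a function of $n$ variables. Sj\"ostrand and Uhlmann \cite{SjUh} removed this overdetermination by restricting the symbol to one ray of frequencies. They considered the derivative $\dot\Lambda$ of the DN map at an analytic potential in a direction $q$. Assuming the kernel of $\dot\Lambda$ analytic off the diagonal, they proved that $q$ is analytic up to the boundary if the symbol of $\dot\Lambda$ along one ray is a classical analytic symbol. We ask the same question for the DN map itself. The theorems of \cite{OAI,CFKU,FK} do not answer it. They start from the exact equality of two DN maps on all local data, whereas here there is one potential, and only the asymptotic behaviour along rays is known.

Let $\Omega\subset\R^n$, $n\ge3$, be a bounded open set with smooth boundary and exterior unit normal $\nu$. Assume that $\partial\Omega$ is analytic near $x_0\in\partial\Omega$, and let $y'=(y_1,\dots,y_{n-1})$ be analytic coordinates on $\partial\Omega$ centered at $x_0$. Put
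\[
P_V=\Delta-V,\qquad V\in C^\infty(\overline\Omega;\C).
\]
We also fix an analytic function $b(y')$ with $b(0)\neq0$. The main case is $b=1$. Throughout, $c$ and $C$ are positive constants which may change from line to line.

A formal classical analytic symbol (cl.a.s.) is a series $\sum_{j\ge-1}\sigma_j(y')t^{-j}$, where the $\sigma_j$ are holomorphic in a fixed complex neighborhood of $0$ and $|\sigma_j|\le C^{j+1}j!$ for $j\ge0$. A realization is the sum over $j\le t/C'$, with $C'$ large. Two realizations differ by $\cO(e^{-ct})$.

\begin{dref}\label{def}
Let $0\ne\eta\in\R^{n-1}$. We say that the DN map of $V$ is analytic along the ray $\R_+\eta$, and write $\eta\in\cA(V)$, if there are a neighborhood $W$ of $x_0$, a realization $\sigma(y',t)$ of a formal cl.a.s., and for all large $t$ a solution $u_t$ of $P_Vu_t=0$ in $\Omega\cap W$, such that $\|u_t\|_{H^2}\le Ct^C$ and
\begin{equation}\label{int.1}
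\|u_t-be^{it\eta\cdot y'}\|_{H^{3/2}(\partial\Omega\cap W)}
+\|\partial_\nu u_t-e^{it\eta\cdot y'}\sigma(y',t)\|_{L^2(\partial\Omega\cap W)}\le Ce^{-ct}.
\end{equation}
All the constants, as well as $W$, may depend on $\eta$.
\end{dref}

The set $\cA(V)$ is a cone. In \cite[Section 1]{SjUh} the symbol of an operator is computed by applying it to $\chi_te^{it\eta\cdot y'}$, where $\chi_t$ is a cutoff smoothed by a Gaussian, so that $\chi_t=1+\cO(e^{-ct})$ near $0$. If the DN map of $V$ satisfies the hypotheses imposed there on $\dot\Lambda$, then the solutions with these Dirichlet data show that $\eta\in\cA(V)$, with $b=1$. Definition \ref{def} requires neither analyticity off the diagonal nor any spectral assumption.

Recall that a subset of $\C^{n-1}$ is pluripolar if it is contained in the set where some plurisubharmonic function $\not\equiv-\infty$ equals $-\infty$. A pluripolar subset of $\R^{n-1}$ has Lebesgue measure zero. Our main result is

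\begin{theo}\label{main}
If $\cA(V)$ is not pluripolar in $\C^{n-1}$, then $V$ is analytic up to the boundary in a neighborhood of $x_0$.
\end{theo}

The converse is standard.

\begin{prop}\label{direct}
If $V$ is analytic up to the boundary near $x_0$, then $\cA(V)=\R^{n-1}\setminus\{0\}$.
\end{prop}

Together they show that a single ray, chosen at random, almost surely decides whether $V$ is analytic.

\begin{cor}\label{ae}
For every $V\in C^\infty(\overline\Omega;\C)$ there is a pluripolar cone $E_V\subset\R^{n-1}$ such that for each nonzero $\eta\notin E_V$, the potential $V$ is analytic up to the boundary near $x_0$ if and only if its DN map is analytic along $\R_+\eta$.
\end{cor}

In Section \ref{bo} we recall the formal symbol $\sum_{j\ge-1}\sigma_j(V,\eta)t^{-j}$ of the DN map along a ray. Its terms $\sigma_{-1}$ and $\sigma_0$ do not depend on $V$. The next result, valid for every ray, says that the other terms are subject to no constraint.

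\begin{theo}\label{range}
Fix $\eta\ne0$. The map $V\mapsto\sum_{j\ge1}\sigma_j(V,\eta)t^{-j}$ is a bijection from the germs of analytic functions at $x_0$ onto the germs of formal cl.a.s.\ with $\sigma_{-1}=\sigma_0=0$.
\end{theo}

There are two further consequences. The first is an analogue along rays of Simon's one-dimensional local Borg--Marchenko theorem \cite{Si}.

\begin{cor}\label{bm}
Let $V_0$ be analytic near $x_0$ and let $V$ be smooth. Suppose that for all $\eta$ in a non-pluripolar set, Definition \ref{def} holds for $V$ with a realization of the symbol of $V_0$. Then $V=V_0$ in $\Omega$ near $x_0$.
\end{cor}

\begin{cor}\label{cond}
Let $0<\gamma\in C^\infty(\overline\Omega)$. In Definition \ref{def}, take $b=1$ and replace $P_V$ and $\partial_\nu$ by $\nabla\cdot\gamma\nabla$ and $\gamma\partial_\nu$. If the resulting set of $\eta$ is not pluripolar, then $\gamma$ is analytic up to the boundary near $x_0$.
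\end{cor}

\begin{remark}\rm
The linear theorem of \cite{SjUh} holds for every ray and for bounded $q$, and is not contained in ours. We do not know whether $E_V$ can always be taken empty. We do not treat $n=2$ or non-smooth $V$.
\end{remark}

Theorem \ref{range} is proved in Section \ref{bo}, and Theorem \ref{main} in Sections \ref{tr}--\ref{ep}. The remaining statements are proved in Section \ref{pr}. We use two results of Feizmohammadi and Krupchyk \cite{FK}, stated as Propositions \ref{cgo} and \ref{pl}. We also borrow their idea of using a nonlocal $\overline\partial$-inequality at a point where a weighted maximum is attained. Their argument needs exponential smallness for all directions of oscillation. Our main task is to obtain this from a thin set of rays.

\section{Heuristics and the Borel transform of the symbol}\label{bo}

We first describe the argument informally. The formal symbol only sees the Taylor series of $V$ at the boundary. By Theorem \ref{range}, analyticity along one ray makes this series converge to an analytic potential $V_0$. The difficulty is to show that the flat function $f=V-V_0$ vanishes.

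Green's formula shows that $\int fUv\,dx$ is exponentially small when $U$ is a WKB solution for $V_0$ with frequency on a good ray, and $v$ is a solution for $V$ which decays away from $x_0$. If $v$ depended holomorphically on its frequency, one could propagate this smallness by the maximum principle. But $V$ is not known to be analytic, and the $\overline\partial$-derivative of $v$ involves all other frequencies with the same real part. What survives is a weaker maximum principle, along one complex hypersurface out of a compact family, which we are not allowed to choose. In Section \ref{lm} we construct a test function which contradicts it for every member of the family.

We now turn to the proofs. Complete $y'$ to boundary normal coordinates $y=(y',y_n)$, where $y_n$ is the distance to $\partial\Omega$. Let $\ell(y',\xi)$ be the length of the covector $\xi$ for the metric of $\partial\Omega$, extended holomorphically to the cone
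\[
{\cal C}=\{\xi\in\C^{n-1};\ |\Im\xi|<\delta_0|\Re\xi|\}.
\]
The small constant $\delta_0$ will be decreased finitely many times. Let $\theta(y,\xi)$ solve
\[
\nabla\theta\cdot\nabla\theta=0,\qquad \theta=i\xi\cdot y',\quad\partial_{y_n}\theta=-\ell\quad\hbox{on }y_n=0.
\]
It is holomorphic for $y$ near $0$ and $\xi\in{\cal C}$, and homogeneous of degree 1 in $\xi$. With $\cT=2\nabla\theta\cdot\nabla+\Delta\theta$, the transport equations are
\begin{equation}\label{bo.1}
\cT a_0=0,\quad \cT a_{j+1}=-P_Va_j,\qquad a_0=b,\quad a_{j+1}=0\quad\hbox{on }y_n=0.
\end{equation}
The function $a_0$ is analytic and independent of $V$. For smooth $V$, (\ref{bo.1}) determines the Taylor series of each $a_j$ at $y_n=0$. Taking $\xi=\eta$, we define
\[
\sigma_{-1}(V,\eta)=b\ell,\qquad\sigma_j(V,\eta)=\partial_\nu a_j|_{y_n=0},\quad j\ge0.
\]

\begin{lemma}\label{formal}
{\rm(a)} The symbols $\sigma_j(V,\eta)$, $j\ge1$, for one $\eta$ determine the Taylor series of $V$ at $y_n=0$, and are determined by it.

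{\rm(b)} If $\eta\in\cA(V)$, the formal symbol in Definition \ref{def} equals $\sum\sigma_j(V,\eta)t^{-j}$ near $0$.
\end{lemma}
\begin{proof}
On $y_n=0$ the coefficient of $\partial_{y_n}$ in $\cT$ is $-2\ell$. Differentiating (\ref{bo.1}) and using induction on $j$, and on $k$ for fixed $j$, we find on $y_n=0$
\[
\partial_{y_n}^ka_j=-b(2\ell)^{-j}\partial_{y_n}^{j+k-2}V+\cdots,\qquad j,k\ge1.
\]
The dots involve only normal derivatives of $V$ of order less than $j+k-2$, and their tangential derivatives. Taking $k=1$ gives (a).

For (b), choose smooth $a_j$ with the prescribed Taylor series and put $u_t^N=e^{t\theta}\sum_{j\le N}a_jt^{-j}$. Since $\Re\theta\le-cy_n$, we have $P_Vu_t^N=\cO(t^{-N})$. Construct $v_t^N$ in the same way, with $-\eta$ in place of $\eta$, with a test function $\varphi(y')$ in place of $b$, and with amplitudes supported near $x_0$. Green's formula for $u_t-u_t^N$ and $v_t^N$ gives
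\[
\int_{\partial\Omega}\varphi e^{-it\eta\cdot y'}\partial_\nu(u_t-u^N_t)\,dS=\cO(t^{C-N}).
\]
As $N$ and $\varphi$ are arbitrary, the two expansions agree.
\end{proof}

This proof uses only the smoothness of $b$ and of the $\sigma_j$.

Suppose now that $V$ is analytic. By the analytic WKB method \cite[Ch.~9]{Sj}, used in the same way in \cite[Section 3]{SjUh}, the $a_j$ are holomorphic for $y$ in a fixed complex neighborhood of $0$ and $\xi\in{\cal C}$, and
\begin{equation}\label{bo.2}
|a_j(y,\xi)|\le C^{j+1}j!\,|\xi|^{-j}.
\end{equation}
With $g=(\xi\cdot\xi)^{1/2}$ and $s_0>0$ small, put
\[
U(y,\xi)=e^{\theta(y,\xi)}a(y,\xi),\qquad
a=a_0+g\int_0^{s_0}e^{-sg}\sum_{j\ge1}a_j\frac{(gs)^j}{j!}\,ds.
\]
Then $a$ is holomorphic and bounded. It differs from $\sum_{j\le|\xi|/C'}a_j$ by $\cO(e^{-c|\xi|})$ in a complex neighborhood of $y=0$, by the usual estimate of the incomplete gamma function. Hence for $|\xi|\ge1$,
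\begin{equation}\label{bo.3}
P_VU=e^\theta\,\cO(e^{-c|\xi|}),\qquad U|_{y_n=0}=be^{i\xi\cdot y'}.
\end{equation}
Moreover, on the boundary $e^{-it\eta\cdot y'}\partial_\nu U(\cdot,t\eta)$ is a realization of $\sum\sigma_j(V,\eta)t^{-j}$, up to $\cO(e^{-ct})$.

\medskip\noindent{\bf Proof of Theorem \ref{range}.}
The map is well defined by (\ref{bo.2}) and injective by Lemma \ref{formal}(a). For surjectivity we use the Borel transform of the amplitude, a Hadamard type series, and close the equation by expressing $V$ through it. The device of closing the equation in this way is familiar from hyperbolic inverse problems \cite{Ro}.

Let $\sigma_j$, $j\ge1$, be given, and let $\sigma_0=\partial_\nu a_0$. Let $X$ be the Banach space of bounded holomorphic functions of $w$ in a small disc $|w|<r$. Then
\[
S(y',w)=\sum_{j\ge0}\sigma_j(y')\frac{(i\eta\cdot y'-w)^j}{j!}
\]
is holomorphic in $y'$ near $0$ with values in $X$. For an $X$-valued function $R(y,w)$ define the scalar function
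\[
{\cal V}[R](y)=a_0^{-1}\bigl(\Delta a_0-(\cT\partial_wR)(y,w)|_{w=\theta(y,\eta)}\bigr),
\]
where $\cT$ acts in $y$ at fixed $w$. Consider the Cauchy problem
\[
\Delta R={\cal V}[R]\,R,\qquad R=b,\quad\partial_\nu R=S\quad\hbox{on }y_n=0.
\]
The functional $F\mapsto F'(\theta(y,\eta))$ is bounded on $X$ and holomorphic in $y$ near $0$. So the right hand side is a quadratic polynomial in $(R,\nabla R)$ whose coefficients are bounded multilinear maps, holomorphic in $y$. The Cauchy--Kowalevski theorem, whose proof by majorants applies to Banach-valued unknowns, gives a holomorphic solution near $0$.

Put $V={\cal V}[R]$ and write $R=\sum_{j\ge0}\widetilde a_j(y)(\theta-w)^j/j!$. Since $\nabla\theta\cdot\nabla\theta=0$, the equation $P_VR=0$ means
\[
P_V\widetilde a_j+\cT\widetilde a_{j+1}=0,\qquad j\ge0.
\]
For the same reason $(\cT\partial_wR)|_{w=\theta}=-\cT\widetilde a_1$, so the definition of $V$ reads $P_Va_0+\cT\widetilde a_1=0$. Thus $P_V(\widetilde a_0-a_0)=0$.

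On $y_n=0$ the Cauchy data give $\widetilde a_0=b$, $\widetilde a_j=0$ for $j\ge1$, and $\partial_\nu\widetilde a_j=\sigma_j$ for $j\ge0$. In particular $\widetilde a_0-a_0$ has zero Cauchy data, and therefore vanishes. So the $\widetilde a_j$ solve (\ref{bo.1}), and $\sigma_j(V,\eta)=\sigma_j$.\hfill$\Box$

\section{An integral transform of $V-V_0$}\label{tr}

Until the end of Section \ref{ep} we assume that $\cA(V)$ is not pluripolar.

As in \cite{DKSU}, apply a Kelvin transformation about the center of an exterior ball touching $\overline\Omega$ only at $x_0$. It multiplies the solutions and the potential by nonvanishing analytic functions, and the new Cauchy data are analytic linear combinations of the old ones. So $\cA(V)$ is unchanged, provided we change $b$. After a rigid motion and a linear change of $y'$, we may assume that $x_0=0$ and
\begin{equation}\label{tr.1}
x_n\ge\kappa|x|^2\quad\hbox{in }\Omega,\qquad y'=x'+\cO(|x|^2),
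\end{equation}
for some $\kappa>0$.

Apply Lemma \ref{formal} and Theorem \ref{range} to one ray in $\cA(V)$. We obtain $V_0$, analytic near $0$, such that $V-V_0$ vanishes to infinite order on $\partial\Omega$ near $0$. Hence $V$ and $V_0$ have the same formal symbol on every ray. From now on $U$ denotes the WKB solution for $V_0$.

Fix a small ball $B$ centered at $0$, such that $|x|\le1$ and $|y|\le1$ in $B$, and such that $V_0$ and $U$ are defined near $\overline B$. Extend $V$ smoothly to $\overline B$ and put
\[
f=(V-V_0)1_{\Omega\cap B}.
\]
We have to show that $f=0$ near $0$. If $B$ and $\delta_0$ are small, then in $\Omega\cap B$
\begin{equation}\label{tr.2}
\Re\theta(x,\xi)\le-\Im\xi\cdot y'-\tfrac12y_n|\Re\xi|\le-\Im\xi\cdot x'+C_0|\Im\xi||x|^2.
\end{equation}
We arrange that $3\delta_0\le1$ and $12C_0\delta_0\le\kappa$.

We shall use the complex geometric optics solutions of \cite{SU1} in the following form.

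\begin{prop}[{\cite[Proposition 2.2]{FK}}]\label{cgo}
Let $V\in C^\infty(\overline B;\C)$. There are $L\ge1$ and solutions $\psi(\cdot,\zeta)\in C^\infty(\overline B)$ of $P_V\psi=0$, defined for $\zeta\in\C^n$ with $\zeta\cdot\zeta=0$ and $|\Re\zeta|\ge L$, such that
\[
\psi(x,\zeta)=e^{x\cdot\zeta}(1+\cO(|\zeta|^{-1}))\quad\hbox{uniformly on }\overline B.
\]
The map $\zeta\mapsto\psi(\cdot,\zeta)\in C(\overline B)$ is continuous. It is $C^1$ along every holomorphic disc $z\mapsto\zeta(z)$ in its domain, and for all $F\in L^1(B)$
\begin{equation}\label{tr.3}
\Bigl|\int F\,\partial_{\bar z}\psi(x,\zeta(z))\,dx\Bigr|\le C\frac{|\partial_z\zeta|}{|\zeta|^2}
\max_{\zeta^*\cdot\zeta^*=0,\ \Re\zeta^*=\Re\zeta(z)}\Bigl|\int F\,\psi(x,\zeta^*)\,dx\Bigr|.
\end{equation}
The constant is independent of $F$ and of the disc.
\end{prop}

For large $\lambda$ put
\[
I_\lambda(\xi,\zeta)=\int f(x)\,U(x,\lambda\xi)\,\psi(x,\lambda\zeta)\,dx.
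\]
This function is holomorphic in $\xi$. We write
\[
\xi=p+iq,\qquad \Re\zeta=(\mu,-\beta),\qquad p,q,\mu\in\R^{n-1},\quad\beta>0.
\]
If $\xi\in{\cal C}$ and $|q|\le6\delta_0\beta$, then (\ref{tr.1}) and (\ref{tr.2}) give in $\Omega\cap B$
\begin{equation}\label{tr.4}
|U(x,\lambda\xi)\psi(x,\lambda\zeta)|\le Ce^{\lambda(|\mu-q||x|-\kappa\beta|x|^2/2)}\le Ce^{\lambda|\mu-q|^2/(2\kappa\beta)}.
\end{equation}
The hypothesis on the rays enters only through the next estimate.

\begin{lemma}\label{ray}
There are a non-pluripolar set $E\subset\{\eta\in\R^{n-1};\,1\le|\eta|\le2\}$ and constants $c_0,C,\lambda_0>0$ such that for $\eta\in E$, $\beta\ge1/2$ and $\lambda\ge\lambda_0$,
\begin{equation}\label{tr.5}
|I_\lambda(\eta,\zeta)|\le C|\zeta|\lambda^C\Bigl(e^{\lambda(|\mu|-c_0\beta)}+e^{\lambda(|\mu|^2/(4\kappa\beta)-c_0)}\Bigr).
\end{equation}
\end{lemma}
\begin{proof}
Let $\eta\in\cA(V)$ and $w=u_\lambda-U(\cdot,\lambda\eta)$. Near $0$, this function is polynomially bounded in $H^2$, and $P_Vw=fU+\cO(e^{-c\lambda})$ by (\ref{bo.3}). Its Cauchy data are $\cO(e^{-c\lambda})$, by (\ref{int.1}) and the equality of the formal symbols.

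Let $\chi$ be a cutoff with small support, equal to 1 near $0$, and write $\psi=\psi(\cdot,\lambda\zeta)$. By interior estimates, $|\psi|+|\nabla\psi|\le C\lambda|\zeta|e^{\lambda x\cdot\Re\zeta}$ on ${\rm supp}\,\chi$. Green's formula gives
\[
\int\chi fU\psi\,dx=\int_\Omega w\,[\Delta,\chi]\psi\,dx+\cO(e^{-c\lambda})\,\lambda|\zeta|\sup_{\Omega\cap B}e^{\lambda x\cdot\Re\zeta}.
\]
In $\Omega\cap B$ we have $x\cdot\Re\zeta\le|\mu||x|-\kappa\beta|x|^2$. This is at most $|\mu|^2/(4\kappa\beta)$ everywhere, and at most $|\mu|-c\beta$ where $\chi\ne1$. The last bound also controls $\int(1-\chi)fU\psi\,dx$. So (\ref{tr.5}) holds with constants depending on $\eta$.

Finally, $\cA(V)$ is a cone, and countable unions of pluripolar sets are pluripolar. Hence the constants can be taken uniform on a non-pluripolar subset of $\{1\le|\eta|\le2\}$.
\end{proof}

We next introduce the set where $I_\lambda$ is not exponentially small. Let
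\[
\cD=\{(\xi,\beta)\in\C^{n-1}\times\R_+;\ |q|<\tfrac12\delta_0\min(|p|,\beta)\},
\]
\[
Z(\xi,\beta)=\{\zeta\in\C^n;\ \zeta\cdot\zeta=0,\ \Re\zeta=(q,-\beta)\},\qquad
J_\lambda(\xi,\beta)=\max_{\zeta\in Z(\xi,\beta)}|I_\lambda(\xi,\zeta)|.
\]
The set $Z(\xi,\beta)$ is a sphere of dimension $n-2$. On any compact subset of $\cD$, the function $J_\lambda$ is continuous for large $\lambda$, and bounded uniformly in $\lambda$ by (\ref{tr.4}).

Let $K$ be the set of $X\in\cD$ for which there are $X_k\to X$ and $\lambda_k\to\infty$ with $\lambda_k^{-1}\log J_{\lambda_k}(X_k)\to0$. Then $K$ is closed in $\cD$ and conic, and
\begin{equation}\label{tr.6}
J_\lambda=\cO(e^{-c\lambda})\quad\hbox{on every compact subset of }\cD\setminus K.
\end{equation}

\begin{lemma}\label{start}
{\rm(a)} There is $C_1$ such that $\beta\le C_1|p|$ on $K$.

{\rm(b)} There is a unit vector $\omega\in\R^{n-1}$ such that $(\omega,1)\notin K$.
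\end{lemma}
\begin{proof}
The open set $O=\{\xi\in{\cal C};\,1/2<|p|<3\}$ is connected, since $n\ge3$. For a compact set $Y\subset\{|\mu|\le1,\ \beta\ge1/2\}$, the function
\[
G_\lambda(\xi)=\lambda^{-1}\log\max\{|I_\lambda(\xi,\zeta)|;\ \zeta\cdot\zeta=0,\ (\mu,\beta)\in Y\}
\]
is plurisubharmonic in $O$ for large $\lambda$, and (\ref{tr.4}) applies to it.

(a) Take $Y=\{|\mu|\le1,\ C_1\le\beta\le C_1'\}$, with $C_1'>C_1$ arbitrary. Then $G_\lambda\le2/(\kappa C_1)+o(1)$ in $O$. If $C_1$ is large, (\ref{tr.5}) gives $G_\lambda\le-c_0/2+o(1)$ on $E$.

Let $u^*$ be the regularized relative extremal function of $E$ in $O$. As $E$ is not pluripolar, $u^*<0$ in $O$, see \cite[Ch.~4]{Kl}. The two constants theorem gives
\[
G_\lambda\le2/(\kappa C_1)+c_0u^*/2+o(1).
\]
For $C_1$ large, independent of $C_1'$, this is at most $-c$ on the compact set $\{3/4\le|p|\le2,\ |q|\le\delta_0|p|/2\}$. So $K$ has no point with $|p|=1$ and $\beta>C_1$.

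(b) Take $Y=\{|\mu|\le\epsilon,\ 1/2\le\beta\le3\}$. For $\epsilon$ small and $\lambda_1$ large, $G=\sup_{\lambda\ge\lambda_1}G_\lambda$ is bounded above in $O$, and $G\le-c_0/4$ on $E$. By the theorem of Bedford and Taylor \cite{BT}, $G$ agrees with its upper semicontinuous regularization outside a pluripolar set. Hence $G<-c_0/5$ in a complex neighborhood of some $\eta_0\in E$. Then $(\eta_0,|\eta_0|)\notin K$, and we take $\omega=\eta_0/|\eta_0|$.
\end{proof}

\section{A local maximum property}\label{lm}

Let $X_0=(\xi_0,\beta_0)\in\cD$ and $\zeta_0\in Z(X_0)$. Since $\zeta_{0,n}\neq0$, there is a unique holomorphic map $\xi\mapsto\zeta(\xi)$ near $\xi_0$ with
\[
\zeta(\xi_0)=\zeta_0,\qquad\zeta'(\xi)=\zeta_0'-i(\xi-\xi_0),\qquad\zeta(\xi)\cdot\zeta(\xi)=0.
\]
Here $\zeta'$ denotes the first $n-1$ components. The function $\beta(\xi)=-\Re\zeta_n(\xi)$ is pluriharmonic, and $\zeta(\xi)\in Z(\xi,\beta(\xi))$. We call the graph of $\beta(\xi)$ the leaf through $X_0$ associated with $\zeta_0$.

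We need its tangent plane. Put $m=-i\zeta'/\zeta_n$. Then $d\beta=\Re(m\cdot d\xi)$ and $m\cdot m=1$. In particular $\Re m\neq0$ and $\Re m\perp\Im m$. Taking real parts in $\zeta'=i\zeta_nm$ gives $q=\beta\Im m-(\Im\zeta_n)\Re m$. Thus, if $q^\perp$ is the component of $q$ orthogonal to $\Re m$,
\begin{equation}\label{lm.1}
\nabla_p\beta=\Re m,\qquad\nabla_q\beta=-\Im m=-q^\perp/\beta.
\end{equation}

The following property resembles the local maximum property of \cite{Sl}. Its proof adapts the maximum argument of \cite{FK}.

\begin{lemma}\label{max}
Let $\phi$ be a smooth real function near $X_0\in K$, and suppose that $\phi|_K$ has a local maximum at $X_0$. Then there is a leaf through $X_0$ such that, at $\xi_0$, the function $\xi\mapsto\phi(\xi,\beta(\xi))$ has vanishing differential and negative semidefinite Levi form.
\end{lemma}
\begin{proof}
It suffices to find a leaf on which the Levi form is $\le0$. Indeed, we can then apply this to $\phi+M(\phi-\phi(X_0))^2$, which adds $2M|\partial\phi|^2$ to the Levi form, and let $M\to\infty$, using the compactness of $Z(X_0)$. After subtracting $|X-X_0|^4$, we may assume that the maximum is strict.

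Suppose that the Levi form has a positive eigenvalue on every leaf through $X_0$. Let $W\subset\cD$ be a compact ball about $X_0$ such that $\phi<\phi(X_0)$ on $K\cap W\setminus\{X_0\}$. By compactness there are a smaller open ball $W'$ about $X_0$ and $r_0,\kappa_0>0$ with the following property. For every $X=(\xi,\beta)\in W'$ and $\zeta\in Z(X)$ there is a unit vector $v\in\C^{n-1}$ such that the disc $X(z)=(\xi+zv,\beta(\xi+zv))$, $|z|\le r_0$, in the corresponding leaf stays in $W$, and
\begin{equation}\label{lm.2}
\phi(X(z))\ge\Re H(z)+\kappa_0|z|^2,\qquad H(0)=\phi(X),
\end{equation}
for some holomorphic quadratic polynomial $H$.

The set $W\setminus W'$ is the union of a set where $\phi\le\phi(X_0)-c$ and a compact set disjoint from $K$. By (\ref{tr.6}), for a fixed small $\epsilon>0$,
\[
e^{\lambda\epsilon\phi}J_\lambda\le Ce^{\lambda(\epsilon\phi(X_0)-c)}\quad\hbox{on }W\setminus W'.
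\]
Since $X_0\in K$, along a sequence $\lambda\to\infty$ the maximum $M_\lambda$ of $e^{\lambda\epsilon\phi}J_\lambda$ over $W$ is at least $e^{\lambda(\epsilon\phi(X_0)-o(1))}$. It is therefore attained at some $X\in W'$.

Choose $\zeta\in Z(X)$ realizing $J_\lambda(X)$, take the corresponding disc, and put
\[
F(z)=M_\lambda^{-1}e^{\lambda\epsilon H(z)}I_\lambda\bigl(\xi+zv,\zeta(\xi+zv)\bigr).
\]
Then $|F(0)|=1$, and $|F(z)|\le e^{-\lambda\epsilon\kappa_0|z|^2}$ by (\ref{lm.2}). The factor $U$ in $I_\lambda$ is holomorphic in $z$, and the frequencies in the maximum in (\ref{tr.3}) form the set $\lambda Z(X(z))$. Hence
\[
|\partial_{\bar z}F|\le C\lambda^{-1}M_\lambda^{-1}e^{\lambda\epsilon\Re H(z)}J_\lambda(X(z))\le C/\lambda.
\]
The Cauchy--Pompeiu formula gives $1\le e^{-\lambda\epsilon\kappa_0r_0^2}+2Cr_0/\lambda$, which fails for large $\lambda$.
\end{proof}

\begin{prop}\label{empty}
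The set $K$ contains no point with $\xi$ real.
\end{prop}
\begin{proof}
Write $\widehat p=p/|p|$. By Lemma \ref{start}(b) there is $\epsilon_0>0$ such that
\begin{equation}\label{lm.3}
(p,\beta)\notin K\quad\hbox{if }p\hbox{ is real},\ |p|=1,\ |p-\omega|<\epsilon_0,\ |\beta-1|<\epsilon_0.
\end{equation}

We first choose a smooth function $k>0$ on $S^{n-2}$ such that at every point with $|\widehat p-\omega|\ge\epsilon_0$ there is a unit tangent vector $v$ with ${\rm Hess}\,k(v,v)\ge1$. One can take $k=Ce^{Ms}$, where $s=\widehat p\cdot\omega$. Indeed, for a suitable $v$ the Hessian equals $k\,(M^2(1-s^2)-Ms)$. For $M$ large this is positive when $s$ stays away from 1, and we then take $C$ large.

For small $\delta>0$ put $h=1-\delta k\in[1/2,1]$ and $N(p)=|p|h(\widehat p)$. If $|p|=1$ and $v\perp p$ is a unit vector, then
\begin{equation}\label{lm.4}
\nabla N=hp+\nabla h,\qquad N''(v,v)=h+{\rm Hess}\,h(v,v),
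\end{equation}
where $h$ is differentiated on the sphere. Decompose $q=q_r\widehat p+q_t$ with $q_t\perp p$, and for large $D$ put
\[
Q=(1-\tfrac\delta2)|q_t|^2-2q_r^2,\qquad\phi_0=\beta^2+Q-D|q|^4/\beta^2.
\]
We choose $\delta$ first and $D$ afterwards.

Suppose that $K$ contains a real point $(p_1,\beta_1)$, and let $c_1=\beta_1/|p_1|$. The function $\phi_0/N^2$ is homogeneous of degree 0, and is at least $c_1^2$ at this point. Consider the points of $K$ where $|p|=1$ and $\phi_0/N^2\ge c_1^2$. As $Q\le\beta^2$ in $\cD$, Lemma \ref{start}(a) shows that they satisfy
\[
c_1/3\le\beta\le C_1,\qquad D|q|^4\le2C_1^4.
\]
For $D$ large they form a compact subset of $\cD$, on which $|q|^2\le\delta c_1^2$. So $\phi_0/N^2$ attains its maximum $c_2^2\ge c_1^2$ over $K$ at a point $X_0$ of this set.

We apply Lemma \ref{max} at $X_0$ to $\phi=\phi_0-c_2^2N^2$, and let $m$ belong to the resulting leaf. Note that $\partial_\beta\phi\ge2\beta$. By (\ref{lm.1}), the vanishing of the differential gives
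\begin{align}
(\partial_\beta\phi)\Re m&=2c_2^2N\nabla N-\nabla_pQ,\label{lm.5}\\
(\partial_\beta\phi)|q^\perp|^2/\beta&=2Q-4D|q|^4/\beta^2.\label{lm.6}
\end{align}
The second equation is the scalar product of the $q$-gradient with $q$.

We claim that $q=0$ at $X_0$. Since $\nabla_pQ=\cO(|q|^2)=\cO(\delta c_2^2)$, equations (\ref{lm.4}) and (\ref{lm.5}) show that the angle between $\Re m$ and $p$ is at most $C_2\delta$, where $C_2$ depends only on $k$. Hence
\[
|q^\perp|^2\ge|q|^2-(|q_r|+C_2\delta|q_t|)^2\ge(1-2C_2^2\delta^2)|q_t|^2-q_r^2.
\]
On the other hand (\ref{lm.6}) gives $|q^\perp|^2\le Q=(1-\delta/2)|q_t|^2-2q_r^2$. If $4C_2^2\delta<1$, these two inequalities force $q=0$.

Thus $m$ is a real unit vector and $\beta=c_2N$. By (\ref{lm.5}), $m=c_2\nabla N$. It follows that
\[
c_2^2=(h^2+|\nabla h|^2)^{-1},\qquad\beta=c_2h=1+\cO(\delta^2).
\]
For small $\delta$, (\ref{lm.3}) now implies $|p-\omega|\ge\epsilon_0$. So there is a real unit vector $v\perp p$ with ${\rm Hess}\,h(v,v)\le-\delta$.

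Restrict $\phi$ to the disc $\xi=p+zv$ in the leaf. There $\beta$ is harmonic, so the Laplacians in $z$ at $z=0$ are
\[
\Delta_z\beta^2=2(m\cdot v)^2,\qquad\Delta_zQ=2-\delta,\qquad
\Delta_z(c_2^2N^2)=2(m\cdot v)^2+2c_2^2NN''(v,v).
\]
The quartic term contributes nothing. Therefore
\[
\Delta_z\phi\ge2-\delta-2\,\frac{h(h-\delta)}{h^2+|\nabla h|^2}\ge2-\delta-2(1-\delta)=\delta>0.
\]
This contradicts the sign of the Levi form in Lemma \ref{max}.
\end{proof}

\section{Decaying solutions for the analytic potential}\label{de}

We now know that $I_\lambda$ is exponentially small for all directions of $\xi$. To use this, we write an arbitrary decaying solution for $V_0$ as a superposition of WKB solutions.

We use analytic elliptic regularity \cite{MN} in its quantitative form. A solution of $P_{V_0}u=0$ in a ball about $0$ extends holomorphically to a fixed complex neighborhood of $0$, where it is bounded by $C\|u\|_{L^2}$. The same holds for a solution in $\Omega$ near $0$ which vanishes on $\partial\Omega$.

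\begin{lemma}\label{dec}
There are $r_1,c,\delta_1>0$ and $C_3>1$ with the following property. Let $\lambda$ be large, let $P_{V_0}u=0$ and $|u|\le e^{-\lambda x_n}$ in $B$, and let $q\in\R^{n-1}$ with $|q|\le\delta_1$. Then there is a function $\alpha(p)$ with $|\alpha|\le C\lambda^{n-1}e^{\lambda|q|}$ such that
\[
u^\sharp(x)=\int_{1/C_3\le|p|\le C_3}\alpha(p)\,U(x,\lambda(p+iq))\,dp
\]
satisfies $\|u-u^\sharp\|_{L^2(\Omega\cap B(0,r_1))}\le Ce^{-c\lambda}$.
\end{lemma}
\begin{proof}
Put $g=u/b$ on $\partial\Omega$. By (\ref{tr.1}), $|g(y')|\le Ce^{-c\lambda|y'|^2}$ for real $y'$. If $r_2$ is small, $g$ is holomorphic and $\cO(e^\lambda)$ for complex $|y'|<2r_2$.

Let $N=[\lambda]$. Choose $0\le\chi_\lambda\le1$, supported in $|y'|\le r_2$ and equal to 1 for $|y'|\le r_2/2$, whose derivatives of order $j\le N$ are bounded by $(CN)^j$, see \cite[Theorem 1.4.2]{Ho}. Let $\widehat g$ be the Fourier transform of $\chi_\lambda g$. The Cauchy inequalities and integration by parts give
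\begin{equation}\label{de.1}
|\widehat g(\xi)|\le Ce^{r_2|\Im\xi|}\min\bigl(1,\,e^\lambda(CN/|\xi|)^N\bigr).
\end{equation}

For low frequencies we claim that
\begin{equation}\label{de.2}
|\widehat g(\xi)|\le Ce^{-c\lambda+C|\xi|},\qquad\xi\in\C^{n-1}.
\end{equation}
Write $dS=\rho(y')dy'$, and solve
\[
P_{V_0}v=0,\qquad v=0,\quad\partial_\nu v=e^{-i\xi\cdot y'}/(b\rho)\quad\hbox{on }\partial\Omega.
\]
By the linear Cauchy--Kowalevski theorem, $v$ exists in a fixed ball about $0$ and is $\cO(e^{C|\xi|})$ there, together with its gradient. Let $\chi_0$ be a fixed cutoff in that ball, equal to 1 near $0$. Green's formula gives
\[
\int\chi_0g\,e^{-i\xi\cdot y'}dy'=\int_\Omega u\,[\Delta,\chi_0]v\,dx=\cO(e^{-c\lambda+C|\xi|}),
\]
because $|u|\le e^{-\kappa\lambda|x|^2}$ in $\Omega\cap B$. Since $(\chi_0-\chi_\lambda)g=\cO(e^{-c\lambda})$, we get (\ref{de.2}).

Put $\alpha(p)=(\lambda/2\pi)^{n-1}\widehat g(\lambda(p+iq))$. Fourier inversion along $\Im\xi=\lambda q$ gives
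\[
\chi_\lambda g=\int\alpha(p)e^{i\lambda(p+iq)\cdot y'}dp.
\]
Fix $C_3$ large, and take $\delta_1<\delta_0/(2C_3)$. By (\ref{de.1}) and (\ref{de.2}), the regions $|p|>C_3$ and $|p|<1/C_3$ contribute $\cO(e^{-c\lambda})$ in $C^2(|y'|\le r_2/2)$. Together with (\ref{bo.3}) and (\ref{tr.2}), this shows that $w=u-u^\sharp$ satisfies
\begin{align*}
w&=\cO(e^{-c\lambda})&&\hbox{in }C^2\hbox{ on }\partial\Omega\cap\{|y'|\le r_2/2\},\\
P_{V_0}w&=\cO(e^{-c\lambda})&&\hbox{in }\Omega\cap B,\\
|w|&\le e^{-\lambda x_n}+C\lambda^{n-1}e^{2\delta_1\lambda-\lambda y_n/(2C_3)}&&\hbox{in }\Omega\cap B.
\end{align*}
Here and below the constants $c$ remain fixed when $\delta_1$ is decreased.

Solve a Dirichlet problem in a small smooth subdomain of $\Omega$ which coincides with $\Omega$ near $0$. This modifies $w$ by $\cO(e^{-c\lambda})$ in $H^2$ so that $P_{V_0}w=0$, and $w=0$ on $\partial\Omega$ near $0$. The new $w$ extends holomorphically to a fixed complex ball about $0$, where it is $\cO(e^{3\delta_1\lambda})$.

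Fix a real ball inside this complex ball, with closure in $\Omega$. If $\delta_1$ is small, $w=\cO(e^{-c\lambda})$ on it. A real ball is not pluripolar, so the two constants theorem gives $w=\cO(e^{(3\delta_1-c\vartheta)\lambda})$ in a fixed neighborhood of $0$. The number $\vartheta>0$ is independent of $\delta_1$. Decreasing $\delta_1$ once more completes the proof.
\end{proof}

\section{End of the proof of the main result}\label{ep}

Let $\psi_0$ be the solutions of Proposition \ref{cgo} for $V_0$, with a common $L$. Let ${\cal P}$ be the set of pairs $(\zeta,\widetilde\zeta)$ of null vectors in $\C^n$ with
\[
|\Re\zeta|,\ |\Re\widetilde\zeta|\ge L,\qquad\Re(\zeta+\widetilde\zeta)=-Ae_n,\quad A\ge1.
\]
For such a pair put $\tau=|\Re(\zeta-\widetilde\zeta)|/A$. Up to a rotation of the coordinates, the following is \cite[Proposition 2.3]{FK}.

\begin{prop}\label{pl}
Let $0<d<1/8$. Let $T:{\cal P}\to\C$ be bounded and continuous, and let $T^*(\zeta,\widetilde\zeta)$ be the maximum of $|T|$ over the pairs in ${\cal P}$ with the same two real parts. Suppose that $T$ is $C^1$ along every holomorphic disc in ${\cal P}$, and that where $\tau\ge d$,
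\[
|\partial_{\bar z}T|\le C\Bigl(\frac{|\partial_z\zeta|}{|\zeta|^2}+\frac{|\partial_z\widetilde\zeta|}{|\widetilde\zeta|^2}\Bigr)T^*,
\]
with $C$ independent of the disc. If $|T|\le Ce^{-cA}$ for $d\le\tau\le2d$, then $|T|\le C'e^{-c'A}$ for $\tau\ge2$, with some $C',c'>0$.
\end{prop}

We apply this to
\[
T(\zeta,\widetilde\zeta)=\int f(x)\psi(x,\zeta)\psi_0(x,\widetilde\zeta)\,dx.
\]
It is bounded because $x_n\ge0$ on ${\rm supp}\,f$. Continuity and the $\overline\partial$-inequality follow from Proposition \ref{cgo}. It remains to prove the exponential bound for $\tau\le2d$, with $d$ small, and we may assume that $A$ is large.

Put $\lambda=A/2$ and $\Re\zeta=\lambda(q,-\beta)$. Then $|q|\le2d$, $|\beta-1|\le2d$, and
\[
|\psi(x,\zeta)|+|\psi_0(x,\widetilde\zeta)|\le Ce^{2d\lambda-\lambda x_n}\quad\hbox{in }B.
\]
The region $|x|\ge r_1$ contributes $\cO(e^{-A\kappa r_1^2})$ to $T$. In the region $|x|<r_1$ we apply Lemma \ref{dec}, with this $q$, to $u=C^{-1}e^{-2d\lambda}\psi_0(\cdot,\widetilde\zeta)$. We then extend the integration back to $\Omega\cap B$, at an exponentially small cost by the first inequality in (\ref{tr.4}) with $\mu=q$. Since $\zeta/\lambda\in Z(p+iq,\beta)$ for every $p$, we obtain
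\[
|T(\zeta,\widetilde\zeta)|\le C\lambda^{n-1}e^{4d\lambda}\Bigl(e^{-c\lambda}+\sup_{1/C_3\le|p|\le C_3}J_\lambda(p+iq,\beta)\Bigr),
\]
with $c$ independent of $d$.

By Proposition \ref{empty}, the real compact set $\{1/C_3\le|p|\le C_3,\ \beta=1\}$ has a compact neighborhood in $\cD$ disjoint from $K$. By (\ref{tr.6}), the supremum is $\cO(e^{-c\lambda})$ for all small $d$, again with $c$ independent of $d$. Fixing $d$ small, we get $|T|\le Ce^{-cA}$ for $\tau\le2d$. By Proposition \ref{pl}, $|T|\le C'e^{-c'A}$ for $\tau\ge2$.

We conclude as in \cite[Section 2.6]{FK}. Fix $A\ge1$ and $\xi'\in\R^{n-1}$. Since $n\ge3$, there are pairs in ${\cal P}$ with $\zeta+\widetilde\zeta=(-i\xi',-A)$ and $\tau\to\infty$, see \cite[(2.22)]{FK}. Along these pairs the amplitudes of $\psi$ and $\psi_0$ tend uniformly to 1. Therefore
\[
\Bigl|\int_0^1e^{-Ax_n}\widehat f(\xi',x_n)\,dx_n\Bigr|\le C'e^{-c'A},\qquad A\ge1,
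\]
where $\widehat f$ is the Fourier transform in $x'$. The integral is a bounded holomorphic function for $\Re A>0$. The Phragm\'en--Lindel\"of and Paley--Wiener theorems, applied as in \cite[Section 2]{SjUh}, give $\widehat f(\xi',x_n)=0$ for almost every $x_n<c'$. As $\xi'$ is arbitrary, $f=0$ for $x_n<c'$. Thus $V=V_0$ in $\Omega$ near $x_0$, and Theorem \ref{main} is proved.

\section{Proof of Proposition \ref{direct} and of the corollaries}\label{pr}

Let $V$ be analytic near $x_0$, and let $U$ be its WKB solution. Choose a smooth subdomain of $\Omega$ which coincides with $\Omega$ near $x_0$, so small that the Dirichlet problem for $P_V$ is well posed in it. Solve $P_Vw_t=P_VU(\cdot,t\eta)$ there with zero boundary values. By (\ref{bo.3}), $w_t=\cO(e^{-ct})$ in $H^2$. Hence $u_t=U(\cdot,t\eta)-w_t$ satisfies Definition \ref{def}, which proves Proposition \ref{direct}.

Corollary \ref{ae} follows by taking $E_V=\emptyset$ if $V$ is analytic up to the boundary near $x_0$, and $E_V=\cA(V)$ otherwise.

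In Corollary \ref{bm}, $V$ is analytic up to the boundary by Theorem \ref{main}. It has the same Taylor series as $V_0$ by Lemma \ref{formal}, so the two coincide near $x_0$.

For Corollary \ref{cond}, let $v_t$ be the solutions of the conductivity equation in the hypothesis, and let $\sum\sigma_j^\gamma t^{-j}$ be their Neumann symbol. Then $u_t=\gamma^{1/2}v_t$ solves $P_Vu_t=0$ with $V=\gamma^{-1/2}\Delta\gamma^{1/2}$. Its Dirichlet amplitude is $b=\gamma^{1/2}|_{\partial\Omega}$, and its Neumann symbol is
\[
b^{-1}\sum\sigma_j^\gamma t^{-j}+\partial_\nu\gamma^{1/2}.
\]
Lemma \ref{formal}(b), which holds for smooth amplitudes, gives
\[
\sigma^\gamma_{-1}=b^2\ell,\qquad\partial_\nu\gamma^{1/2}=\partial_\nu a_0-b^{-1}\sigma_0^\gamma.
\]
The first identity shows that $b$ is analytic near $0$. Then $a_0$ is analytic, and by the second identity so is $\partial_\nu\gamma^{1/2}$. Hence $\cA(V)$, defined with this $b$, is not pluripolar, and $V$ is analytic by Theorem \ref{main}. Finally $\gamma^{1/2}$ solves $P_V\gamma^{1/2}=0$ with analytic Dirichlet data, so it is analytic up to the boundary near $x_0$ by \cite{MN}.

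\end{document}
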